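\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Eu}{\mathcal{E}}
\newcommand{\pt}{\mathrm{pt}}
\begin{document}
\title{The Kodaira dimension of rational quotients\\ and symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Two complex projective manifolds $X$ and $Y$ are called {\it symplectically equivalent} if some diffeomorphism $\psi:X\cong Y$ pulls back a K\"ahler form of $Y$ to a form which can be joined, through symplectic forms, to a K\"ahler form of $X$. Such a $\psi$ preserves the Chern classes and the Gromov-Witten invariants (cf \cite{liti}, \cite{siebert}). We are interested in how much of the birational classification it preserves.

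The first step of this classification is the following construction (cf \cite{campana}, \cite{kmm}, \cite{ghs}).

\begin{Defi} The rational quotient of $X$ is the base of an almost holomorphic map $X\dashrightarrow B$ whose general fiber is rationally connected and whose base is not uniruled. It exists and is unique up to birational equivalence.
\end{Defi}

Thus $X$ is uniruled when $\dim B<\dim X$, and rationally connected when $B$ is a point. The following is known.

\begin{theo}\label{known} Uniruledness is invariant under symplectic equivalence (Koll\'ar \cite{kollar}, Ruan \cite{ruan}). In dimension $3$, so is rational connectedness (Voisin \cite{voisin} for Fano $3$-folds and for $b_2\leq2$, Tian \cite{tian} in general).
\end{theo}

Wu \cite{wu} recently extended the Fano case to all dimensions. These results concern the dimension of $B$. The next step of the classification is its Kodaira dimension.

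\begin{ques}\label{question} Are the Kodaira dimension and the canonical volume of the rational quotient invariant under symplectic equivalence?
\end{ques}

When $X$ is a surface, the answer is yes, even for diffeomorphisms. This is the Van de Ven conjecture and its refinement for plurigenera (\cite{fq}, \cite{fm}). We answer question \ref{question} for all uniruled $3$-folds.

\begin{theo}\label{th3} Let $X$ and $Y$ be symplectically equivalent uniruled projective $3$-folds. Then their rational quotients have the same dimension and the same Kodaira dimension. If they are surfaces, their minimal models have the same $K^2$. If they are of general type, all their plurigenera agree.
\end{theo}

The equality of dimensions is essentially contained in theorem \ref{known}. The rest comes from a result which holds in any dimension.

\begin{theo}\label{thmain} Let $X$ and $Y$ be symplectically equivalent projective manifolds of dimension $b+1\geq2$. Assume that their rational quotients are birational to smooth projective varieties $B$ and $B'$ of dimension $b$, with nef canonical classes. Then
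$$K_B^{\,b}=K_{B'}^{\,b},$$
and there is a linear isomorphism $H^{even}(B,\CC)\cong H^{even}(B',\CC)$ which transforms the cup product with $K_B$ into the cup product with $K_{B'}$.
\end{theo}

In particular $K_B$ and $K_{B'}$ have the same numerical dimension, and $B$ is of general type if and only if $B'$ is. The Kodaira dimensions agree whenever abundance holds for $B$ and $B'$, for instance if $b\leq3$. The maps $X\dashrightarrow B$ and $Y\dashrightarrow B'$ are not required to be morphisms, and no condition is put on their degenerate fibers.

\begin{rema}{\rm Theorem \ref{th3} fails for diffeomorphisms, by the construction of \cite{ruan3}. A simply connected Dolgachev surface is $h$-cobordant to a Barlow surface blown up once. Their products with $\PP^1$ are thus diffeomorphic, while the two surfaces have Kodaira dimensions $1$ and $2$.}
\end{rema}

\begin{rema}{\rm We do not settle question \ref{question} in general. The proof uses that the general fiber is a curve and that the base has a smooth minimal model. In particular it says nothing when $X$ is not uniruled, a case studied for $3$-folds in \cite{wu3}.}
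\end{rema}

Let us describe the proof and its main difficulty. The only rational curve through a general point of $X$ is the fiber $C$. So the invariants with a point insertion, which prove the first part of theorem \ref{known}, carry no information on $K_B$. They do show that the Euler operator of quantum cohomology has the eigenvalues $\pm2s$, where $s^2$ is the Novikov variable of $C$. We prove that the formal monodromy of the quantum connection at the eigenvalue $+2s$ is given by the cup product with $K_B$ (theorem \ref{thcomp}).

The use of such summands of the quantum connection as birational invariants is due to Katzarkov, Kontsevich, Pantev and Yu \cite{kkpy}, and rests on Iritani's blow-up formula \cite{iritani}. If $X$ is birational to $B\times\PP^1$, one concludes with the K\"unneth formula (see \cite{koto} for projective bundles). In general $X$ is only birational to a conic bundle, with a discriminant $\Delta$, over a blow-up $S$ of $B$. The two eigenvalues then play different roles, as the two components of Kuznetsov's decomposition \cite{kuznetsov} suggest: $+2s$ sees $K_S$, and $-2s$ sees $K_S+\frac12\Delta$.

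The difficulty is to pass from $S$ to $B$. One has to show that each exceptional divisor of $S\rightarrow B$ is detected by Gromov-Witten invariants of $X$. These divisors may lie in $\Delta$, and the rational curves above them may be obstructed. We do not count these curves. We transplant the germ of the fibration into a fibration over $\PP^b$, where associativity deduces what we need from a count of sections over a general line.

\vspace{0.5cm}

In section \ref{sec1} we define the summand and prove its birational invariance. In section \ref{sec2} we compute it for a conic bundle, counting only the curves contracted to $B$. In section \ref{sec3} we show that the other curves do not change it when $K_B$ is nef, and we prove theorems \ref{th3} and \ref{thmain}.

\section{\label{sec1} Study of the quantum connection of $X$}

In this section $X$ is a projective manifold of dimension $b+1$ whose rational quotient has dimension $b\geq1$. We denote by $i:C\hookrightarrow X$ a very general fiber, and also by $C$ its class.

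Let $H(X)=H^{even}(X,\CC)$, with its Poincar\'e pairing $(\,,\,)$. A class in $H^{2k}(X)$ is said to have degree $k$, and $\deg$ is the corresponding grading operator. Curve classes are taken in $H_2(X,\QQ)$. Let $\tau=\sum_{k\geq2}\tau_k$, where $\tau_k$ is a class of degree $k$ with indeterminate coordinates. The quantum product and the Euler class are
$$(a*a',a'')=\sum_{\beta,\,l}\frac{Q^\beta}{l!}\,GW^X_{0,\beta}(a,a',a'',\underbrace{\tau,\ldots,\tau}_{l}),\qquad
\Eu=c_1(X)+\sum_k(1-k)\tau_k.$$
Give $Q^\beta$ the degree $c_1(X)\cdot\beta$, and the coordinates of $\tau_k$ the degree $1-k$. Let $\Lambda_X$ be the ring of finite sums of homogeneous series $\sum p_\beta(\tau)Q^\beta$, where $\beta$ runs through the monoid generated by the effective classes and $\frac12C$. It is an integral domain, which contains the structure constants and the element
$$s:=Q^{C/2}.$$
For $a$ of degree $\geq2$, let $\partial_a$ be the derivative with respect to $\tau$ in the direction $a$. For $a$ of degree $1$, let $\partial_aQ^\beta=(a\cdot\beta)Q^\beta$. The quantum connection consists of the commuting operators
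$$\nabla_a=\partial_a+z^{-1}a*,\qquad \nabla_z=z\partial_z-z^{-1}\Eu*+\deg-\tfrac{b+1}{2}.$$

\begin{lemm}\label{ideal} For $x\in H(C)$ and $a\in H(X)$, one has $a*i_*x=i_*(i^*a*x)$, where the product on $H(C)$ is given by $h*h=s^2$, $h$ being the class of a point.
\end{lemm}
{\bf Proof.} Fix $\beta$. As the base is not uniruled, it has a dense open set over which the fibration is a smooth proper morphism, and such that a genus $0$ stable map of class $\beta$ which meets one of these fibers is contained in it. An invariant with an insertion $i_*x$ is thus an invariant of the fiber $C$, by compatibility of virtual classes with base change (cf \cite{befa}). Finally $i^*\tau=0$.
\cqfd

So the plane $I$ spanned by $\pt$ and $C$ is stable under the connection, and $\Eu*$ has the eigenvalues $\pm2s$ on it. Put
$$\pi=\pt+sC,\qquad\chi(a)=(a,\pi).$$
Then $a*\pi=\chi(a)\pi$. Hence $\chi$ is a character of the quantum algebra, and $\chi(\Eu)=2s$. The lemma also gives
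\begin{equation}\label{cupC} C*a=C\cup a=(\pt,a)\,C+(C,a)\,\pt,\end{equation}
so that the operator $\Pi:=z^{-b}\,C\,\cup$ commutes with the connection.

We recall two standard facts on formal connections.
\begin{enumerate}
\item[(a)] Suppose the characteristic polynomial of $\Eu*$ is a product of comaximal monic factors. The corresponding decomposition at $z=0$ lifts uniquely, over power series in $z$, to a $\nabla_z$-stable decomposition. It is preserved by the $\nabla_a$ and by the linear operators commuting with $\nabla_z$. There is no non zero morphism, even after inverting $z$, between two such connections whose polar parts have no common eigenvalue. (All this is checked order by order in $z$, because $\mathrm{ad}(\Eu*)$ is invertible on the off-diagonal blocks.)
\item[(b)] Over $\KK((z))$, with $\KK$ algebraically closed of characteristic $0$, a connection $\nabla_z$ is in a unique way the sum of a semisimple connection and of a nilpotent linear operator commuting with it \cite{levelt}.
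\end{enumerate}

\begin{Defi} Let $\KK$ be an algebraically closed field containing $\Lambda_X$. We denote by $V_X$ the summand of $H(X)\otimes\KK((z))$ attached to the eigenvalue $2s$, and by $N_X$ the nilpotent part of $\nabla_z$ on $V_X$.
\end{Defi}

The {\it numerical data} of $X$ will be the ranks of the $N_X^k$, $k\geq0$, and the set of $v\in\CC$ such that $N_X^b=v\,\Pi$ on $V_X$. They do not depend on $\KK$.

\begin{prop}\label{birational} The numerical data of $X$ are birational invariants.
\end{prop}

Let $\varphi:\widetilde X\rightarrow X$ be the blow-up of a connected submanifold $Z$ of codimension $r\geq2$, with exceptional divisor $D$. In the next statement the parameter $t$ has components of all degrees. The product at $t$ is obtained from ours by the substitution
\begin{equation}\label{subst} Q^\beta\mapsto Q^\beta e^{t_1\cdot\beta},\qquad\tau\mapsto t_{\geq2},\end{equation}
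and $t_0$ is added to $\Eu$. The Novikov variable of a class $\beta$ on $\widetilde X$ is written $Q^{\varphi_*\beta}q^{-D\cdot\beta}$. We keep only the even part of the statement.

\begin{theo}\label{thiri} {\rm (Iritani \cite{iritani}, theorems 1.1 and 5.18)} There is an invertible formal change of variables $\tilde t\mapsto(t,\varsigma_1,\ldots,\varsigma_{r-1})$ from $H(\widetilde X)$ to $H(X)\oplus H(Z)^{r-1}$, and an isomorphism
$$\Psi=(\Psi_X,\Psi_1,\ldots,\Psi_{r-1}):H(\widetilde X)\rightarrow H(X)\oplus H(Z)^{r-1}$$
with coefficients in $\CC[z]((q^{-1/(2r-2)}))[[Q,\tilde t]]$. It intertwines the quantum connections, in the variables $z,\tilde t,Q,q$, and the pairings $(a(-z),a'(z))$. At $Q=\tilde t=0$, one has $t=O(q^{-1})$ and $\Psi_X\circ\varphi^*=\mathrm{id}+O(q^{-1})$.
\end{theo}

{\bf Proof of proposition \ref{birational}.} By weak factorization \cite{akmw}, it suffices to compare $X$ and $\widetilde X$. The general fiber misses $Z$, and we identify the planes $I$ of $X$ and $\widetilde X$ by $\varphi^*$. We first show that $\Psi$ is the identity on $I$.

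Let $L$ be the fundamental solution for $X$. It is horizontal in $t$, equals $e^{-t/z}$ at $Q=0$, and satisfies $\nabla_a L=L\circ z^{-1}a$ for the derivation in $Q$ attached to a class $a$ of degree $1$. Let $\widetilde L$ be the restriction to $I$ of the fundamental solution for $\widetilde X$. By lemma \ref{ideal}, $L_{\mid I}$ and $\widetilde L$ are the fundamental solutions for $\PP^1$ at the parameters $i^*t$ and $i^*\tilde t$. In particular $\widetilde L$ does not involve $q$, and
$$T:=L^{-1}\circ\Psi_X\circ\widetilde L:I\rightarrow H(X)$$
is defined over $\CC[z^{\pm1}]((q^{-1/(2r-2)}))[[Q,\tilde t]]$.

As $\Psi$ is horizontal and $D\cup I=0$, the map $T$ depends neither on $\tilde t$ nor on $q$. The coefficient $T_\beta$ of $Q^\beta$ satisfies
$$(a\cdot\beta)\,T_\beta=z^{-1}(T_\beta\circ a-a\circ T_\beta),\qquad a\in H^2(X).$$
The right hand side is a nilpotent operator applied to $T_\beta$, so $T_\beta=0$ for $\beta\not=0$. Thus $T$ equals its constant term. By the last sentence of theorem \ref{thiri}, this is the inclusion of $I$.

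Hence $\Psi_{X\mid I}=L\circ\widetilde L^{-1}$ maps $I$ to $I$. At $z=0$ it is invertible, by the same sentence, and it intertwines the Euler operators. Their eigenvalues on $I$ are
$$t_0\pm2Q^{C/2}e^{t_1\cdot C/2}\quad{\rm and}\quad\tilde t_0\pm2Q^{C/2}e^{\tilde t_1\cdot C/2}.$$
It follows that $i^*t=i^*\tilde t$, and therefore that $\Psi_{X\mid I}$ is the identity.

In the coordinates $(t,\varsigma)$, the derivative along the degree $0$ component of $\varsigma_j$ kills these two eigenvalues. It takes the value $1$ on every eigenvalue of the $j$-th summand $H(Z)$. So these eigenvalues are different, and $\Psi_{j\mid I}=0$ by (a).

Since $\Psi$ is an isometry, (\ref{cupC}) now shows that it transforms $\Pi$ into $\Pi\oplus0$. The substitutions (\ref{subst}) map $\Lambda_X$ and $\Lambda_{\widetilde X}$ to a common algebraically closed field, and send the two elements $s$ to the same element. They are injective: for $\Lambda_X$, look at the terms of lowest degree in $Q$ and use the invertibility of the change of variables. The common term $t_0=\tilde t_0$ only adds a scalar to $\nabla_z$. So $\Psi_X$ induces an isomorphism $V_{\widetilde X}\cong V_X$ compatible with $\nabla_z$ and $\Pi$. By (b), it is also compatible with the nilpotent parts.
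\cqfd

\section{\label{sec2} The case where $X$ is a conic bundle}

Let $B$ be a smooth projective model of the rational quotient. The generic fiber is a conic over $\CC(B)$, which we write
$$x_0^2=a_1x_1^2+a_2x_2^2,\qquad a_1,a_2\in\CC(B)^*.$$
On a smooth model $S$ of $B$, call {\it color} of a prime divisor the pair of orders of $a_1,a_2$ along it, modulo $2$. Let $D_1,D_2,D_3$ be the sums of the prime divisors of colors $(1,0)$, $(0,1)$, $(1,1)$, and let $\Delta=D_1+D_2+D_3$. We use an elementary variant of Sarkisov's standard models \cite{sarkisov}.

\begin{lemm}\label{model} There is a sequence $S=B_m\rightarrow\ldots\rightarrow B_0=B$ of blow-ups along smooth connected centers of codimension $\geq2$, such that
\begin{equation}\label{good} D_1,D_2,D_3\ \mbox{are smooth, pairwise transverse, and have no common point.}\end{equation}
Whenever (\ref{good}) holds, the conic extends to a flat conic bundle over $S$, with smooth total space and discriminant $\Delta$.
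\end{lemm}
{\bf Proof.} First make the union of the divisors of $a_1$ and $a_2$ a simple normal crossing divisor. Then blow up, one after the other, the intersections of two components of the same non zero color. Finally blow up $D_1\cap D_2\cap D_3$. The exceptional divisors of the last two steps have color $0$, so we get (\ref{good}).

Write $\mathrm{div}\,a_l=D_l+D_3+2A_l$ for $l=1,2$. Rescaling $x_0,x_1,x_2$ by local equations of $D_3,A_1,A_2$ defines a $\PP^2$-bundle over $S$. In it the closure of the conic has local equation $d_3x_0^2=d_1x_1^2+d_2x_2^2$, where $d_l$ is an equation of $D_l$. It is smooth, and flat over $S$, by (\ref{good}).
\cqfd

In the rest of this section $f:X\rightarrow S$ is this conic bundle. We denote by $g_j:X\rightarrow B_j$ the induced maps, and put $g=g_0$ and $R=H(B)$. We let $R$ act on $H(X)$ through $g^*$. The class $\pt_B$ then acts as $C\,\cup$.

Let $\Lambda_0\subset\Lambda_X$ be the subring of series supported on classes contracted by $g$. Let $*_0$ be the product obtained by counting only these classes. It is $R$-linear, it defines a flat connection, and it satisfies lemma \ref{ideal}.

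We choose a field of coefficients as follows. Let $\Gamma$ be the kernel of $N_1(X)_\QQ\rightarrow N_1(B)_\QQ$, and let $\omega$ be a K\"ahler class which is injective on $\Gamma$. Consider the series $\sum_{\beta\in\Gamma}c_\beta Q^\beta$, $c_\beta\in\CC(\tau)$, with finitely many terms below any given $\omega$-degree. They form a field. Let $K$ be its algebraic closure. The $\partial_a$ act on $K$, and their common kernel is $\CC$.

\begin{prop}\label{relative} The summand $V_0\subset H(X)\otimes K[[z]]$ attached to the eigenvalue $2s$ of $\Eu*_0$ is free of rank $1$ over $R\otimes K[[z]]$. For a suitable generator, the connection on $V_0$ is
$$\nabla_z=z\partial_z+\deg+\alpha-z^{-1}\Big(2s-K_B+\sum_{k\geq2}u_k\Big),$$
with $\alpha\in K$ and $u_k\in H^{2k}(B)\otimes K$.
\end{prop}

We first work with the small quantum product and with fewer Novikov variables. Let $\xi=-K_{X/S}$, and let $E_l$ be the pull-back to $X$ of the exceptional divisor of $B_l\rightarrow B_{l-1}$. For $0\leq j\leq m$, let $\star_j$ be the product at $\tau=0$ which counts the classes contracted by $g_j$, with the substitution
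\begin{equation}\label{special} Q^\beta\mapsto s^{\,\xi\cdot\beta}\prod_{l>j}y_l^{-E_l\cdot\beta}.\end{equation}
The class $\xi$ is $f$-ample, and $-E_l$ is ample on the fibers of $B_l\rightarrow B_{l-1}$. So $\star_j$ is defined over the field $F_j$, where
$$F_m=\CC((s)),\qquad F_j=F_{j+1}((y_{j+1})).$$
For $j<m$ it is even defined over $F_{j+1}[[y_{j+1}]]$, and it reduces to $\star_{j+1}$ at $y_{j+1}=0$.

We have
\begin{equation}\label{square}\xi\star_m\xi=\xi^2+s\,f^*\Delta+4s^2.\end{equation}
Indeed, the curves of $\xi$-degree $1$ are the lines in the singular conics. Their family has the expected dimension, is generically unobstructed, and covers $f^{-1}(\Delta)$ once. The last term is given by lemma \ref{ideal}, and there is no other for reasons of degree.

These products are local over $B_j$. Each coefficient of an operator $a\,\star_j$ is a Borel-Moore class on $X\times_{B_j}X$, so it acts on $Rg_{j*}\CC$ (cf \cite{cg}, section 8.6). Write $X_W=g_j^{-1}(W)$ for $W\subset B_j$. The operators $a\,\star_j$ thus act on the groups $H^*(X_W,F_j)$, compatibly with restrictions and Mayer-Vietoris sequences. For a point $p$ and a small ball $U$ around it, $H^*(X_p,F_j)=H^*(X_U,F_j)$ is an algebra for $\star_j$. It depends only on the restriction of $X,\xi,E_l$ to an \'etale neighborhood of $p$. Restricting to a general fiber over $U$ shows that $\chi$ is a character of this algebra.

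Let $P_j(W)$ be the direct summand of $H^*(X_W,F_j)$ on which the commuting operators
$$(\xi-2s)\star_j,\qquad E_l\star_j\quad(l>j)$$
are all nilpotent.

\begin{lemm}\label{fibers} For every closed algebraic subset $W\subset B_j$, pull-back followed by projection is an isomorphism $H^*(W,F_j)\cong P_j(W)$.
\end{lemm}

The proof rests on the following lemma, which we prove afterwards.

\begin{lemm}\label{lambda} For $j<m$ and $p\in B_j$, there is an even class $\lambda\in H^*(X_p,F_j)$ such that $E_{j+1}\star_j\lambda=0$ and $\chi(\lambda)\not=0$.
\end{lemm}

{\bf Proof of lemma \ref{fibers}.} Triangulate $W$ so that $Rg_{j*}\CC$ is constructible, and cover $W$ by the open stars of the vertices. Their intersections are again open stars, and the cohomology above an open star is that of a fiber. By Mayer-Vietoris, it suffices to treat the case where $W$ is a point $p$.

Now $P_j(p)$ is a factor of the algebra $H^*(X_p,F_j)$, and the image of $1$ is its unit. This factor is non zero, because $\chi$ vanishes on $\xi-2s$ and on the $E_l$. We show by descending induction on $j$ that it has dimension $1$.

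Let $j=m$. By (\ref{square}), the classes $1$ and $\xi$ span a subalgebra of $H^*(X_p,F_m)$ on which $\xi$ has the simple eigenvalues $\pm2s$. This is the whole algebra, unless $X_p$ is a union of two distinct lines $\ell_1,\ell_2$. In that case $f^{-1}(\Delta)$ has two branches $G_1\supset\ell_1$ and $G_2\supset\ell_2$ near $X_p$, and the missing class is $\delta=G_1-G_2$. We have $\delta\cdot\ell_1=-2$, $\delta\cdot\ell_2=2$ and $\delta\cdot C=0$, so
$$\xi\star_m\delta=s\,(-2G_1+2G_2)=-2s\,\delta.$$
Thus $2s$ is a simple eigenvalue in all cases.

Let now $j<m$, and put $y=y_{j+1}$, $E=E_{j+1}$. The fiber $W'$ of $B_{j+1}\rightarrow B_j$ over $p$ is a projective space, possibly a point. The algebra $H^*(X_p,F_{j+1}[[y]])$ reduces modulo $y$ to $H^*(X_{W'},F_{j+1})$. By Hensel's lemma, the factor $P_{j+1}(W')$ lifts to a factor $M$. On the complementary factor, $\xi-2s$ and the $E_l$, $l>j+1$, generate the unit ideal. Hence $P_j(p)$ is a factor of $M[1/y]$.

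By induction $M/yM\cong H^*(W',F_{j+1})$, which is generated by $E$. By Nakayama's lemma, $M$ is generated by $E$ as well. So $P_j(p)\cong F_j[E]/(E^d)$ for some $d\geq1$. The component of $\lambda$ in this local algebra is a unit, since $\chi(\lambda)\not=0$. It is killed by $E$, so $d=1$.
\cqfd

{\bf Proof of lemma \ref{lambda}.} We first transplant the germ of $g_j$ at $p$ to $\PP^b$, by a general projection as in Gabber's presentation lemma (cf \cite{chk}).

Write $S$ as the blow-up of $B_j$ along an ideal $\mathfrak a$ whose zero set has codimension $\geq2$. Let $\Sigma\subset B_j$ be a divisor containing $p$, this zero set, and the zeros and poles of $a_1,a_2$. A general linear projection $\phi:B_j\rightarrow\PP^b$ is finite, is \'etale at $p$, and satisfies $\phi^{-1}(o)\cap\Sigma=\{p\}$, where $o=\phi(p)$.

Let $Z$ be any closed subscheme supported on $\Sigma$. Near $o$, the map $\phi_{\mid Z}$ is a closed immersion, because it is finite and unramified with at most one point above $o$. Moreover $Z=\phi^{-1}(\phi(Z))$ near $p$, because a section of an \'etale map is open. Hence $\mathfrak a$ is, near $p$, the pull-back of an ideal $\mathfrak a'$ on $\PP^b$, whose zero set has codimension $\geq2$. Let $S'$ be the blow-up of $\PP^b$ along $\mathfrak a'$. For the same reason, the divisors $E_l$, $l>j$, come near $p$ from exceptional divisors of $S'$. Let $a'_1,a'_2\in\CC(\PP^b)$ be the norms of $a_1,a_2$. The functions $\phi^*a_l'/a_l$ are units at $p$, so they are squares in an \'etale neighborhood of $p$.

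Let $\Omega\subset\PP^b$ be the largest open set above which $S'$ is smooth and $a'_1,a'_2$ satisfy (\ref{good}). It contains $o$, and its complement has codimension $\geq2$. Lemma \ref{model} gives a conic bundle above $\Omega$. Complete it to a projective manifold $X'$ with a morphism $g':X'\rightarrow\PP^b$. Then $X$ and $X'$ are isomorphic over a common \'etale neighborhood of $p$ and $o$. The classes $\xi$ and $E_l$ are defined on $X'$ above $\Omega$, and we extend them to divisor classes on $X'$.

Let $H=g'^*\mathcal O(1)$ and $E=E_{j+1}$. Write the small quantum product of $X'$ as $\sum_d*^{(d)}$, where $*^{(d)}$ collects the classes of $H$-degree $d$. The part of $H$-degree $1$ of the identity $E*(H*\pi)=H*(E*\pi)$ is
$$E*^{(0)}(H*^{(1)}\pi)+E*^{(1)}(H\cup\pi)=H\cup(E*^{(1)}\pi)+H*^{(1)}(E*^{(0)}\pi).$$
Here $H\cup\pi=0$. Lemma \ref{ideal} holds for $*^{(0)}$, with the same proof, so $E*^{(0)}\pi=\chi(E)\pi=0$. Finally $H$ vanishes on $X'_o$. The restriction $\lambda$ of $H*^{(1)}\pi$ to $X'_o=X_p$ is therefore killed by $E$.

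We check that the substitution (\ref{special}) makes sense in $\lambda$. A class $\beta$ which contributes is represented by a connected curve meeting $X'_o$ and a general fiber. This curve lies above a general line through $o$. Such a line is contained in $\Omega$, and meets the zero set of $\mathfrak a'$ at most at $o$. The image of the curve in $S'$ is thus the strict transform of the line, plus an effective cycle in the fiber over $o$. As $\xi$ is relatively ample over $S'$, we obtain an iterated Laurent series, as we did for $\star_j$. So $\lambda\in H^*(X_p,F_j)$ and $E\star_j\lambda=0$.

It remains to compute
$$\chi(\lambda)=\sum_{H\cdot\beta=1}Q^\beta\,GW^{X'}_{0,\beta}(\pi,\pi).$$
A connected curve of $H$-degree $1$ which meets two general fibers lies in the smooth surface $T=g'^{-1}(\ell)$, where $\ell$ is a general line. The normal bundle of $T$ is a sum of copies of $H$. On such a curve it has no $H^1$, and no non zero section vanishing at the two marked points. So these invariants are equal to those of $T$. As $T$ misses the $E_l$, we get
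$$\chi(\lambda)=\sum_{\beta\cdot C=1}s^{\,\xi\cdot\beta}\Big(GW^T_{0,\beta}(\pt,\pt)+2s\,GW^T_{0,\beta}(\pt,C)+s^2\,GW^T_{0,\beta}(C,C)\Big).$$
On a surface these genus $0$ invariants are nonnegative, since they count immersed spheres, all with positive sign by automatic regularity (cf \cite{ms}). Furthermore $T$ is a blow-up of a Hirzebruch surface, which deforms to $\mathbb F_0$ or $\mathbb F_1$. It thus has a section class of square $0$ or $1$ whose invariant through one, resp. two points is $1$. Hence $\chi(\lambda)\not=0$.
\cqfd

{\bf Proof of proposition \ref{relative}.} Let $e$ be the unit of the local factor of $(H(X)\otimes K,*_0)$ with character $\chi$. We have $\pt_B\,e=C*_0e\not=0$, because $C$ has a non zero component along the eigenvector $\pi$. Every non zero element of $R\otimes K$ divides $\pt_B$, so $R\otimes K$ injects into this factor.

Now specialize by $\tau=0$ and (\ref{special}), with $j=0$. For a general complex linear combination $\Theta$ of $\xi-2s$ and the $E_l$, the generalized kernel of $\Theta\star_0$ on $H(X)\otimes F_0$ is the even part of $P_0(B)$. By lemma \ref{fibers}, it is free of rank $1$ over $R\otimes F_0$. By semicontinuity, the generalized kernel of $\Theta*_0$ has dimension at most $\dim R$. It contains our local factor, since $\chi(\Theta)=0$. So both are equal to $(R\otimes K)e$, and we can write
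$$\Eu*_0e=(2s+u_1+u_2+\ldots)\,e,\qquad u_k\in H^{2k}(B)\otimes K.$$
As the dimension does not jump, $e$ and the $u_k$ have their coefficients in the local ring of $\Lambda_0$ at the specialization.

No other local factor has the eigenvalue $2s$. Indeed, by flatness, $\partial_a(\Eu*_0)-a*_0$ is the commutator of $a*_0$ with the grading operator. Taking the trace on a local factor with character $\chi'$, we find $\chi'(a)=\partial_a\chi'(\Eu)$ for all $a$ of positive degree. So $\chi'(\Eu)$ determines $\chi'$.

For $\sigma\in R$ of degree $k$, the operator $z^{-k}\sigma$ commutes with $\nabla_z$. By (a), $V_0$ is an $R$-module, and it is free of rank $1$ over $R\otimes K[[z]]$ by Nakayama's lemma. Let $w$ be a generator, and write $\nabla_zw=\theta w$ and $\nabla_aw=\theta_aw$. The polar part of $\theta$ is $-z^{-1}(2s+u_1+\ldots)$. Replacing $w$ by $\exp(\rho)w$ adds $(z\partial_z+\deg)\rho$ to $\theta$. So we may assume that the regular part of $\theta$ is a scalar $\alpha$.

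It remains to show that $u_1=-K_B$. Flatness gives $\partial_a\theta=(z\partial_z+\deg)\theta_a$. The right hand side has no component in $z^{-1}H^2(B)$. So $u_1$ is killed by all the $\partial_a$. It is therefore a constant class, which we may compute after specialization.

Let $\gamma\in R$ be of degree $b-1$, and let $d$ be the intersection number $\gamma\cdot\Delta$ on $S$. A connected curve contracted by $g$ but not by $f$ lies above the images of the centers of the blow-ups. These have dimension $\leq b-2$, so $\gamma$ vanishes on them. Hence (\ref{square}) remains true for $\star_0$ after multiplication by $\gamma$. Using the standard formulas $f_*\xi=2$ and $f_*(\xi^2)=-\Delta$, it becomes
$$\gamma\,(\xi\star_0\xi)=-\tfrac d2\,\pt_B\,\xi+s\,d\,\pt_B+4s^2\gamma.$$
Write $\xi\star_0e=(2s+x+\ldots)e$, with $x$ of degree $1$, and multiply this identity by $e$. We get
$$4s^2\gamma+4s\,\gamma x=-s\,d\,\pt_B+s\,d\,\pt_B+4s^2\gamma.$$
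Thus $\gamma x=0$ for all $\gamma$, that is $x=0$. Finally $c_1(X)=\xi-f^*K_S$ and $\gamma K_S=\gamma K_B$. So $\gamma u_1=-\gamma K_B$ for all $\gamma$.
\cqfd

\begin{rema}{\rm With $-2s$ in place of $2s$, the two terms in $d$ add up instead of cancelling. This is why the other eigenvalue sees $K_S+\frac12\Delta$.}
\end{rema}

\section{\label{sec3} Proofs of the main results}

\begin{theo}\label{thcomp} Let $X$ be a projective manifold of dimension $b+1\geq2$, whose rational quotient is birational to a smooth projective variety $B$ of dimension $b$ with $K_B$ nef. Then for all $k\geq0$, the rank of $N_X^k$ is the rank of the cup product with $K_B^k$ on $H(B)$. Moreover $\Pi\not=0$ on $V_X$, and
$$N_X^b=(K_B^{\,b})\,\Pi.$$
\end{theo}
{\bf Proof.} The statement only involves the numerical data. By proposition \ref{birational}, we may assume that $X$ is the conic bundle of section \ref{sec2}. We will show that the curves which are not contracted by $g$ change the connection of proposition \ref{relative} only by a gauge transformation which is meromorphic in $z$.

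Replace $\tau$ by $\tau+g^*\sigma$, where $\sigma=\sum_{k\geq2}\sigma_k$ is a class on $B$ with new indeterminate coordinates. Choose a section of $N_1(X)_\QQ\rightarrow N_1(B)_\QQ$. We can then expand the structure constants in the monomials $Q^\gamma$, where $\gamma$ is an effective class on $B$. The term $\gamma=0$ is $*_0$, and does not depend on $\sigma$.

For $\gamma\not=0$, the coefficient of $Q^\gamma$ is a polynomial in $\sigma$ over $K$. Indeed, the $l$-tuples of points lying on a curve of class $\gamma$ form a subset of $B^l$ of dimension at most $l+c_\gamma$, for some constant $c_\gamma$. The class $\sigma^{\otimes l}$ has degree $\geq2l$, so it vanishes on this subset when $l>c_\gamma$. The connection is thus defined over
$$\mathcal O=K[\sigma][[Q^\gamma]].$$
We write $O(Q)$ for series without term $\gamma=0$. For $a\in R$ of positive degree, $\partial_a$ now denotes the $K$-linear derivation of $\mathcal O$ given by $a$, in the variables $Q^\gamma$ or $\sigma$.

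Modulo $O(Q)$, the class $\sigma$ adds to $\Eu*_0$ a nilpotent operator commuting with it. By Hensel's lemma and (a), $V_0$ extends to a summand $V$ of $H(X)\otimes\mathcal O[[z]]$. By proposition \ref{relative}, its reduction modulo $O(Q)$ is $R\otimes K[\sigma][[z]]$, with the operators
$$\nabla^0_a=\partial_a+z^{-1}a,\qquad\nabla^0_z=z\partial_z+\deg+\alpha-z^{-1}(2s+\eta),\qquad\Pi^0=z^{-b}\pt_B,$$
where
$$\eta=-K_B+\sum_{k\geq2}\big(u_k+(1-k)\sigma_k\big).$$
The same formulas define commuting operators on
$$\mathcal M=R\otimes K[\sigma]((z))[[Q^\gamma]].$$

Let $A$ be an ample class on $B$. There is a unique $\mathcal O[[z]]$-linear map $G:V\rightarrow\mathcal M$, equal to the identity modulo $O(Q)$, such that $G\nabla_A=\nabla^0_AG$. It is constructed order by order, because $(A\cdot\gamma)+z^{-1}\mathrm{ad}A$ is invertible for $\gamma\not=0$. For the same reason, a linear operator which is $O(Q)$ and commutes with $\nabla_A^0$ is zero. So $G$ also transforms $\nabla_a,\nabla_z,\Pi$ into $\nabla_a^0,\nabla_z^0,\Pi^0$. The poles in $z$ of the coefficients of $G$ might a priori be unbounded.

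\begin{lemm}\label{bounded} There is $c\in\mathcal O$, $c=O(Q)$, such that the matrix of $e^{c/z}G$ has its entries in $z^{-b}\mathcal O[[z]]$.
\end{lemm}

Assume the lemma and set $\sigma=0$. Let $\KK$ be an algebraically closed field containing $K[[Q^\gamma]]$, hence $\Lambda_X$. Then $e^{c/z}G$ is an isomorphism
$$(V\otimes\KK((z)),\,\nabla_z,\,\Pi)\cong(R\otimes\KK((z)),\,\nabla_z^0+c/z,\,\Pi^0).$$
By (a), the only eigenvalue of $\Eu*$ on $V$ is $2s-c$. On the other hand, $2s$ is an eigenvalue of $\Eu*$ by lemma \ref{ideal}. It does not occur on the complement of $V$, as one sees modulo $O(Q)$. Hence $c=0$ and $V\otimes\KK((z))=V_X$.

Conjugation by $\exp\big(\sum_{k\geq2}\frac{u_k}{(k-1)z}\big)$ removes the $u_k$ from $\nabla^0_z$, and does not change $\Pi^0$. The connection becomes
$$\big(z\partial_z+\deg+\alpha-2s/z\big)+z^{-1}K_B.$$
The first term is diagonal. The second is nilpotent and commutes with it. By (b), $N_X=z^{-1}K_B$. As $\Pi=z^{-b}\pt_B$, the theorem follows.
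\cqfd

{\bf Proof of lemma \ref{bounded}.} We use a normalized generator, as in \cite{barannikov}. Let $\mathcal M_-\subset\mathcal M$ consist of the series with only negative powers of $z$. For $c=O(Q)$, put $\mathcal L=e^{c/z}G(V)$. This module is stable under $z\nabla^0_z$ and the $z\nabla_a^0$, and $\mathcal M=\mathcal L\oplus\mathcal M_-$. Let
$$\zeta=1+\sum_{\gamma\not=0}Q^\gamma\zeta_\gamma$$
be the unique element of $\mathcal L\cap(1+\mathcal M_-)$. Adding $c'Q^\gamma$ to $c$ adds $c'Q^\gamma/z$ to $\zeta$, up to terms of higher $A$-degree. We can thus choose $c$ inductively so that $\zeta$ has no component in $z^{-1}H^0(B)$.

Put $\nabla^0_1=z^{-1}$, and let $a$ run through a homogeneous basis of $R$ containing $1$. The elements $z\nabla_a^0\zeta$ belong to $\mathcal L$, have no positive power of $z$, and have constant terms $a+O(Q)$. So they generate $\mathcal L$ over $\mathcal O[[z]]$, and they form a basis of $\mathcal L\cap z\mathcal M_-$ over $\mathcal O$.

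Extend $a\mapsto\nabla_a^0$ and $a\mapsto\partial_a$ by $\mathcal O$-linearity, and consider the operator
$$\mathcal G=\nabla_z^0+\nabla^0_\eta+2s/z-\alpha=z\partial_z+\deg+\partial_\eta.$$
The element $z\mathcal G\zeta$ lies in $\mathcal L\cap z\mathcal M_-$ and is $O(Q)$. Hence
\begin{equation}\label{euler}\mathcal G\zeta=\sum_a\mu_a\nabla^0_a\zeta,\qquad\mu_a\in\mathcal O,\quad\mu_a=O(Q).\end{equation}
Comparing the components in $z^{-1}H^0(B)$ gives $\mu_1=0$.

Give $z^lH^{2k}(B)$ the weight $l+k$. For $a$ of positive degree, $\nabla_a^0$ does not lower weights. We claim that $\zeta$ has no component of negative weight. Otherwise, take $\gamma$ of minimal $A$-degree such that $\zeta_\gamma$ has a non zero component $\zeta'$ of some weight $\nu<0$. The coefficient of $Q^\gamma$ in the right hand side of (\ref{euler}) has weights $\geq0$, by minimality. So
$$\Big(\nu-K_B\cdot\gamma+\sum_{k\geq2}\partial_{\,u_k+(1-k)\sigma_k}\Big)\zeta'=0.$$
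The derivation in this formula acts on $K[\sigma]$ triangularly with respect to the degree, and its eigenvalues are integers $\leq0$. Since $K_B$ is nef, $\nu-K_B\cdot\gamma<0$. The operator is therefore injective, which is a contradiction.

Hence all the elements of $\mathcal L$ have weights $\geq0$. As $R$ is concentrated in degrees $\leq b$, their poles have order at most $b$.
\cqfd

{\bf Proof of theorem \ref{thmain}.} The diffeomorphism $\psi$ identifies the cohomology rings, the first Chern classes and the Gromov-Witten invariants of $X$ and $Y$. It identifies the classes of the general fibers, because by lemma \ref{ideal}, $C$ is the only class $\beta\not=0$ such that $GW^X_{0,\beta}(\pt)\not=0$.

Consider the series supported on the monoid generated by $\frac12C$ and the classes which carry a non zero invariant. They form a common subring of $\Lambda_X$ and $\Lambda_Y$. Over this subring the two quantum connections, the elements $s$ and the operators $\Pi$ coincide. So $X$ and $Y$ have the same numerical data.

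By theorem \ref{thcomp}, $K_B^{\,b}=K_{B'}^{\,b}$, and the cup products with $K_B^k$ and $K_{B'}^k$ have the same rank for all $k\geq0$. The cup products with $K_B$ and $K_{B'}$ thus have the same Jordan form.
\cqfd

{\bf Proof of theorem \ref{th3}.} By theorem \ref{known}, if one of the two rational quotients is a point, so is the other.

Suppose that the rational quotient of $Y$ is a curve. It has positive genus, so $Y$ maps to it and all the rational curves of $Y$ lie in fibers. The general fiber is a rational surface. Its invariants $GW_{0,\beta}(\pt,\pt)$ are nonnegative and not all zero. Hence $GW^Y_{0,\beta}(\pt,A^2)\not=0$ for an ample class $A$ and some $\beta$. If the rational quotient of $X$ were a surface, lemma \ref{ideal} would give $GW^X_{0,\beta}(\pt,a)=0$ for all $a\in H^4(X)$. So it is a curve as well. The two curves have the same genus, namely $\frac12b_1(X)$.

In the remaining case both quotients are non-ruled surfaces. Their minimal models $B$ and $B'$ are smooth with nef canonical class, so theorem \ref{thmain} applies. It gives $K_B^2=K_{B'}^2$, and shows that $K_B$ is numerically trivial if and only if $K_{B'}$ is. These two data determine the Kodaira dimension of a minimal non-ruled surface.

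Finally, $q(B)=\frac12b_1(X)$ and $\chi(\mathcal O_B)=\chi(\mathcal O_X)=\frac1{24}c_1(X)c_2(X)$ are preserved by $\psi$, hence so is $p_g(B)$. When $B$ is of general type, its other plurigenera are
$$h^0(B,lK_B)=\chi(\mathcal O_B)+\frac{l(l-1)}2K_B^2,\qquad l\geq2,$$
so they agree with those of $B'$.
\cqfd

\end{document}
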